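\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\FF{{\mathcal F}}
\def\PP{{\mathcal P}}
\def\EE{{\mathcal E}}
\def\In{\operatorname{In}}

\begin{document}
\title{Slopes of holonomy and the failure of the parametric $h$-principle for codimension one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Thurston, every hyperplane field on a closed manifold is homotopic to a foliation. For orientable $3$-manifolds, Eynard-Bontemps proved that the inclusion of foliations into plane fields is bijective on connected components and surjective on homotopy groups, and asked whether it is a weak homotopy equivalence. We show that it is not: in every degree $k\ge1$ and at every base point, the kernel on $\pi_k$ has infinite rank. On all other closed manifolds of dimension at least $3$, every homotopy class of hyperplane fields contains infinitely many connected components of foliations. The obstructions compare the holonomy germs on the two sides of separating leaves. They are defined for $C^1$ foliations and the $C^0$ topology on tangent planes.
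\end{abstract}

Let $M$ be a closed connected manifold of dimension $n\ge3$. Denote by $\PP(M)$ the space of smooth co-oriented hyperplane fields on $M$, with the $C^\infty$ topology, and by $\FF(M)$ the subspace of integrable ones, that is, of codimension one foliations. Wood \cite{Wo} for $n=3$, and Thurston \cite{Th} in general, proved that every component of $\PP(M)$ meets $\FF(M)$. We study the parametric form of this statement, which is raised as a question for $n=3$ in \cite{Ey2}:
\begin{center}
\emph{Is the inclusion $\FF(M)\to\PP(M)$ a weak homotopy equivalence?}
\end{center}
For orientable $3$-manifolds, there is substantial evidence that it is. Extending work of Larcanch\'e \cite{La}, and using her theorem with Bonatti \cite{BEy} on commuting diffeomorphisms of the interval, Eynard-Bontemps \cite{Ey2} showed that the inclusion induces a bijection between connected components and a surjection on every homotopy group.

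The main difficulty in \cite{Ey2} comes from torus leaves, and it is one of the reasons for studying centralizers on the half-line. If such a leaf is isolated on one side, its holonomy on that side is generated by two commuting germs. By the theorems of Szekeres \cite{Sz} and Kopell \cite{Ko}, these are the time-$1$ and time-$\alpha$ maps of a $C^1$ vector field. Building on an example of Sergeraert \cite{Se}, Eynard showed that this field can fail to be $C^2$ for any Liouville number $\alpha$ \cite{Ey1}, and later that it is smooth when $\alpha$ is Diophantine \cite{Ey3}. We will see that $\alpha$ also has a topological role. It can take different values on the two sides of a leaf, and the difference obstructs deformations, however much regularity one gives up.

To make the last point precise, let $\FF^1(M)$ be the space of co-oriented codimension one foliations defined by a $C^1$ atlas, with the topology of \emph{uniform} convergence of the co-oriented tangent planes. The inclusion $\FF(M)\to\FF^1(M)$ is continuous.

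\begin{theorem}\label{t:A}
Let $M$ be a closed orientable $3$-manifold, $F\in\FF(M)$ and $k\ge1$. The kernel of
$$\pi_k(\FF(M),F)\longrightarrow\pi_k(\PP(M),F)$$
contains infinitely many elements whose images in $H_k(\FF^1(M);\R)$ are linearly independent.
\end{theorem}

These spheres of foliations, and their contractions among plane fields, can be taken equal to $F$ outside any given neighbourhood of an embedded closed transversal. Hence one does not recover an $h$-principle by fixing a Reeb component, in the way one fixes an overtwisted disc in contact geometry \cite{El}. On all other manifolds, the failure already occurs for connected components.

\begin{theorem}\label{t:B}
Assume that $n\ge4$, or that $n=3$ and $M$ is not orientable. Then every component of $\PP(M)$ contains infinitely many smooth foliations which lie in pairwise distinct connected components of $\FF^1(M)$, and therefore of $\FF(M)$. For every $m$, one of these components consists of foliations with at least $m$ compact leaves.
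\end{theorem}

For $n\ge4$, Meigniez \cite{Me} proved that every component of $\PP(M)$ contains a foliation whose leaves are all dense. By Theorem \ref{t:B}, it also contains foliations which cannot be deformed to such a one. Combining the two theorems with \cite{Ey2}, we obtain the following answer to the question above.

\begin{corollary}
Let $M$ be a closed connected manifold of dimension at least $3$ with $\PP(M)\ne\emptyset$. The inclusion $\FF(M)\to\PP(M)$ is not a weak homotopy equivalence. It induces a bijection between connected components if and only if $M$ is an orientable $3$-manifold.
\end{corollary}

The earlier results of this kind that we know of either restrict the deformations or concern higher codimension. Vogel \cite{Vo} and Bowden \cite{Bo} found taut foliations which are homotopic as plane fields but not through \emph{taut} foliations. Hurder \cite{Hu} distinguished foliations of higher codimension with homotopic tangent bundles by means of rigid secondary classes. No such class is available in codimension one, where the Godbillon--Vey class varies continuously.

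Several of our ingredients are classical. The compactness arguments for closed leaves go back to Haefliger \cite{Ha} and Novikov \cite{No}. Stacks of parallel compact leaves and their stability under perturbation were studied by Bonatti and Firmo \cite{BF}, and the slopes on the two sides of a torus leaf play a part in \cite{Bo,Ey2,Vo}. The invariant behind Theorem \ref{t:B} is built from a mod $2$ fixed point index, in the spirit of Fuller \cite{Fu}. Our contribution is to turn these local data into cohomology classes of the whole space of foliations, and to prove that they are not zero.

We do not determine the homotopy type of $\FF(M)$. In particular, we leave open whether two foliations of a manifold of dimension at least $4$ which have no compact leaves and are homotopic as hyperplane fields can be joined by a path of foliations.

\section{Overview}\label{s:overview}

This section describes the two mechanisms informally. The proofs occupy Sections \ref{s:tools} to \ref{s:spheres}.

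\subsection{A loop of foliations}

A leaf which separates $M$ meets no closed transversal. Since closed transversals survive perturbations, a limit of separating leaves is again a separating leaf, even when the foliation varies. In a family, such leaves can therefore disappear only through a local bifurcation. They cannot grow and converge to a noncompact leaf.

Let $L$ be a separating torus leaf, isolated among compact leaves. On each side of $L$, the leaves spiral in a direction given by a half-line of $H^1(L;\R)$. In the notation of the introduction, it is spanned by $\pm(1,\alpha)$. If $L$ bounds a tubular neighbourhood of a null-homologous knot, the meridian and the longitude allow us to measure the angle between the two directions. We call it the \emph{jump}. When $L$ splits into several parallel leaves, their jumps add up to approximately that of $L$, and $L$ can disappear only if its jump is zero. Thus the sum of the jumps of all tori of a given knot type is a continuous function $\FF^1(M)\to\R/\Z$.

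Now take a thickened torus bounded by two leaves with opposite co-orientations, and make the direction of spiralling between them turn once. Only one of the two leaves is co-oriented out of a solid torus, and we count only that one. Our function then has degree $\pm1$ on this loop. There are infinitely many knot types, whereas $\pi_1\PP(M)$ is finitely generated. This gives Theorem \ref{t:A} for $k=1$. For larger $k$, we use cup products of jumps over chains of $k$ nested tori.

\subsection{Leaves with first Betti number one}

If $\pi_1(L)$ is infinite cyclic, there are only two directions of spiralling, so the jump is locally constant. The same is true when $L$ is a Klein bottle. Neither kind of leaf occurs in a co-oriented foliation of an orientable $3$-manifold. On the other manifolds, we can insert any number of such leaves with nonzero jump without changing the homotopy class of the hyperplane field. Counting modulo $2$ the collections of them which bound disjoint regions gives Theorem \ref{t:B}.

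\section{Notations and toolbox}\label{s:tools}

Foliations are elements of $\FF^1(M)$, and vector fields are smooth. For a curve or a vector field, ``transverse'' means positively transverse.

\paragraph{Tubes.} A \emph{tube} of a smooth foliation is an embedded copy of
$$V=(D^{n-1}\times\R)/\,(x,s+1)\sim(Ax,s)$$
on which the foliation is defined by $ds$. Here $A$ is the identity or the reflection in the last coordinate. Every smooth foliation of $M$ has an embedded closed transversal, and every such transversal is the core of arbitrarily thin tubes. We write $r=|x|$. If $\varphi$ is a smooth function which vanishes near $r=1$ and equals a constant multiple of $\pi$ near $r=0$, the form
\begin{equation}\label{e:twist}
\sin\varphi(r)\,dr+\cos\varphi(r)\,ds
\end{equation}
is smooth, nonsingular and integrable. We may substitute it for $ds$ in the tube. This is Reeb's turbulization, possibly repeated.

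\paragraph{Lifts.} Let $Z$ be a vector field transverse to a foliation $F$, with flow $Z^t$. A \emph{lift} to $F$ of a piecewise $C^1$ path $\gamma$ is a path $t\mapsto Z^{u(t)}(\gamma(t))$ in a leaf of $F$, with $u$ continuous. If it exists, it is determined by $u(0)$.

\begin{lemma}\label{l:lift}
Let $Z$ be transverse to $F$ and let $\ell,\varepsilon>0$. There are $\delta>0$ and a neighbourhood $U$ of $F$ in $\FF^1(M)$ such that every path of length at most $\ell$ in a leaf of $F$ lifts to every $F'\in U$, from any initial value $|u(0)|<\delta$, and the lift satisfies $|u|<\varepsilon$.
\end{lemma}

\begin{proof}
Cut the path into a bounded number of pieces, each well inside one of finitely many charts in which $F$ is given by a $C^1$ submersion $q$. The foliations near $F$ are uniformly transverse to $Z$. Hence, as long as $|u|\le1$, the lift has bounded length. Along a piece of the lift, $q$ then varies by at most a constant times the uniform distance $\Delta$ between $TF'$ and $TF$. Since $dq(Z)$ lies between two positive constants, $|u|$ is at most a constant times $|u_0|+\Delta$ on this piece, where $u_0$ is its value at the beginning of the piece. The lemma follows by induction on the pieces.
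\end{proof}

In particular, the endpoint of the lift of a fixed path depends continuously on the foliation and on $u(0)$.

\begin{lemma}\label{l:commute}
\textup{(a)} Let $f$ and $g$ be increasing local homeomorphisms of $\R$ such that $f^{\pm1}$ and $g^{\pm1}$ are defined and commute on an interval $I$. If each of $f,g$ has a fixed point in $I$, they have a common one in $I$.

\textup{(b)} Let $\Z^2$ act on an open interval by increasing homeomorphisms, without a common fixed point. There is a nonzero linear form $\tau$ on $\R^2$ such that $\gamma z>z$ for all $z$ whenever $\gamma\in\Z^2$ and $\tau(\gamma)>0$.
\end{lemma}

\begin{proof}
(a) Suppose that $f(y)=y$ and $g(y')=y'$, with $y<y'$ for instance. Inverting $g$ if necessary, assume $g(y)\ge y$. The points $g^i(y)$ are fixed by $f$ and form a nondecreasing sequence in $[y,y']$. Their limit is a common fixed point.

(b) By (a), one generator has no fixed point, so we may assume that it is a translation of $\R$. Take for $\tau$ the Poincar\'e translation number.
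\end{proof}

\paragraph{Walls.} A \emph{wall} is a closed connected co-oriented $C^1$ hypersurface $L$ which separates $M$. Its \emph{inside} $\In(L)$ is the closure of the component of $M\setminus L$ out of which the co-orientation points. A \emph{wall of $F$} is a leaf of $F$ which is a wall. A path transverse to $F$ can leave the inside of such a leaf but cannot enter it. So it meets the leaf at most once, and no closed transversal meets a wall of $F$.

We treat two settings at the same time. In each of them, certain walls are said to be \emph{marked}.
\begin{itemize}
\item[(I)] A wall is marked if its fundamental group is $\Z$ or the Klein bottle group. We give the line $H^1(L;\R)$ the norm for which the integral generators have length $1$.
\item[(II)] The manifold $M$ is oriented and $n=3$. A wall is marked if its inside is a solid torus whose core is zero in $H_1(M;\Z)$. The meridian and the Seifert longitude, oriented so as to have intersection number $1$, form a basis of $H_1(L;\Z)$ defined up to a common sign. We declare the dual basis of $H^1(L;\R)$ to be positive and orthonormal.
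\end{itemize}
These structures are preserved by ambient isotopies. For unit vectors $\sigma,\sigma'\in H^1(L;\R)$, let $\angle(\sigma,\sigma')\in\R/\Z$ be the angle from $\sigma$ to $\sigma'$, divided by $2\pi$. In setting (I), it is $0$ or $\frac12$.

\section{The jump of a stack of leaves}\label{s:jump}

\subsection{Stacks}

Let $L$ be a wall transverse to a vector field $Z$. An orbit meets $L$ at most once, so $(y,t)\mapsto Z^t(y)$ is an open embedding of $L\times\R$ in $M$. We call its image the \emph{$Z$-collar} of $L$. The walls transverse to $Z$ which have the same collar are exactly the graphs of $C^1$ functions $L\to\R$. Having chosen $x_0\in L$, we call the value of such a function at $x_0$ the \emph{height} of its graph.

If $Z$ is transverse to $F$, a \emph{$Z$-stack} of $F$ is the set, assumed nonempty, of all walls of $F$ with a given $Z$-collar. A stack is totally ordered by height, or equivalently by inclusion of insides. Either all of its walls are marked or none is.

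\begin{lemma}\label{l:limit}
Let $F_j\to F$ in $\FF^1(M)$, let $L_j$ be a wall of $F_j$, and let $x_j\in L_j$ converge to $x$. Then the leaf $L$ of $F$ through $x$ is a wall. Moreover, if $Z$ is transverse to $F$, then for large $j$ the wall $L_j$ is the graph of a function $u_j$ in the $Z$-collar of $L$, and $u_j\to0$ uniformly.
\end{lemma}

\begin{proof}
Write $x_j=Z^{t_j}(y_j)$, where $t_j\to0$ and $y_j\to x$ in $L$. Suppose that $L$ contains both $y$ and $Z^t(y)$ for some $t>0$. Join $y_j$ to these two points by paths of bounded length in $L$, and lift these paths to $L_j$. By Lemma \ref{l:lift}, $L_j$ contains $Z^{\varepsilon_j}(y)$ and $Z^{t+\varepsilon_j'}(y)$, with $\varepsilon_j,\varepsilon_j'\to0$. This is impossible for a wall. Hence $L$ meets each sufficiently small foliation box in at most one plaque, and $L$ is compact.

Every $y\in L$ is now joined to $y_j$ by a path of uniformly bounded length. So $L_j$ contains a point $Z^{u_j(y)}(y)$, with $u_j\to0$ uniformly. The number $u_j(y)$ is unique because $L_j$ is a wall, and $u_j$ is $C^1$ by transversality. Its graph is open and closed in $L_j$, hence equal to $L_j$. Finally $L$ separates $M$, since it is isotopic to $L_j$.
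\end{proof}

\begin{proposition}\label{p:chart}
Let $Z$ be transverse to $F_0$.
\begin{enumerate}
\item The foliation $F_0$ has finitely many $Z$-stacks, and the set of heights of each one is compact.
\item A wall of $F_0$ which meets the closed region between two walls of a stack belongs to that stack.
\item Let $C_1,\dots,C_p$ be the collars of the stacks. There are pairwise disjoint compact regions $N_i\subset C_i$, each bounded by two disjoint graphs, and an open neighbourhood $U$ of $F_0$, such that every $F\in U$ is transverse to $Z$ and every wall of $F$ is a graph in the interior of some $N_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Point 1 follows from the compactness of $M$ and Lemma \ref{l:limit} with $F_j=F_0$.

A wall as in point 2 is contained in the region, because distinct leaves are disjoint. Its projection along $Z$ to a wall of the stack is an injective local diffeomorphism between closed connected manifolds. It is therefore a graph.

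By point 2 and connectedness, the closed regions between the extreme walls of the different stacks are pairwise disjoint. Let the $N_i$ be disjoint thickenings of these regions along $Z$. If no neighbourhood $U$ were suitable, we would get a sequence of walls contradicting Lemma \ref{l:limit}.
\end{proof}

We call $(U,Z,(N_i))$ a \emph{chart} at $F_0$.

\subsection{Slopes and jumps}

Let $L$ be a marked wall of $F$, and let $z$ be an increasing coordinate on a transversal which meets $L$ at $z=0$. For $\gamma\in\pi_1(L)$, let $h_\gamma(z)$ be the endpoint of the lift of $\gamma$ starting at $z$. Assume that $L$ is \emph{isolated from above}, meaning that no wall of $F$ passes through a small $z>0$. The \emph{upper slope} of $L$ is the unit vector $\sigma_+(L)\in H^1(L;\R)$ such that
\begin{equation}\label{e:slope}
\langle\sigma_+(L),\gamma\rangle>0\quad\Longrightarrow\quad h_\gamma(z)>z\ \text{ for all small }z>0.
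\end{equation}
There is at most one such vector, because two distinct unit vectors take opposite signs on some integral class. Its existence is part of Lemma \ref{l:tau} below. If $L$ is isolated from below, the \emph{lower slope} $\sigma_-(L)$ is defined by the same implication, for small $z<0$. Neither slope depends on the transversal.

Stacks do depend on the vector field. To compare two vector fields $Z$ and $Z'$ transverse to $F$, call \emph{block} any nonempty intersection of a $Z$-stack with a $Z'$-stack. Taking $Z'=Z$, we see that stacks are blocks. By Proposition \ref{p:chart}, a block is an interval for the order of each of its two stacks. By Lemma \ref{l:limit}, it has a lowest wall $L_-$, isolated from below, and a highest wall $L_+$, isolated from above. The product region between them identifies their cohomology groups. The \emph{jump} of a marked block $B$ is
$$\mu(B)=\angle\bigl(\sigma_-(L_-),\sigma_+(L_+)\bigr)\in\R/\Z .$$
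We also set $\mu(\emptyset)=0$.

\begin{proposition}\label{p:jump}
Let $Z$ and $Z'$ be vector fields, and let $O\subset\FF^1(M)$ be the open set of foliations transverse to both.
\begin{enumerate}
\item For $F\in O$, the jump of a marked $Z$-stack is the sum of the jumps of the blocks into which the $Z'$-stacks divide it.
\item Fix a $Z$-collar $C$ and a $Z'$-collar $C'$ of marked walls, and let $B_F$ be the set of walls of $F$ having both collars. Then $F\mapsto\mu(B_F)$ is continuous on $O$.
\end{enumerate}
\end{proposition}

This rests on the following lemma, which attaches a slope to every leaf near a stack that is not a wall.

\begin{lemma}\label{l:tau}
Let $C=L\times\R$ be the collar of a marked $Z$-stack of $F_0$, with extreme heights $a\le b$. There are an open interval $J\supset[a,b]$ and a neighbourhood $U$ of $F_0$ with the following properties. For $F\in U$, let $X_F\subset J$ be the set of heights in $J$ of the walls of $F$ with collar $C$. Then the set
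$$\{(F,z)\in U\times J:\ z\notin X_F\}$$
is open, and there is a continuous map $\tau$ from it to the unit sphere of $H^1(L;\R)$ such that $\tau(F,\cdot)$ is constant on every component $(z_1,z_2)$ of $J\setminus X_F$. This constant is the upper slope of the wall at height $z_1$ if $z_1\in J$, and the lower slope of the wall at height $z_2$ if $z_2\in J$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:jump} using Lemma \ref{l:tau}]
A stack is divided into finitely many blocks, and two consecutive blocks are separated by a component of $J\setminus X_F$. The upper slope at the top of the first block thus equals the lower slope at the bottom of the second. The angles add up, which proves point 1.

For point 2, fix $F_0\in O$. If $B_{F_0}$ is empty, then so is $B_F$ for $F$ near $F_0$, by Lemma \ref{l:limit}. Otherwise, choose $z_-<z_+$ in $J\setminus X_{F_0}$ such that $B_{F_0}$ consists of the walls with collar $C$ and height in $(z_-,z_+)$. The same description of $B_F$ holds for $F$ near $F_0$. Indeed, by Lemma \ref{l:limit}, a sequence of walls violating it would have a subsequence converging to a wall of $F_0$. This limit would eventually have the same two collars as the terms of the subsequence, and, if its $Z$-collar is $C$, its height would be the limit of their heights. It would then violate the description of $B_{F_0}$. Therefore
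$$\mu(B_F)=\angle\bigl(\tau(F,z_-),\tau(F,z_+)\bigr)$$
for $F$ near $F_0$. This includes the case where $B_F$ is empty, since $z_-$ and $z_+$ then lie in the same component of $J\setminus X_F$. The right-hand side is continuous in $F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tau}]
Every path in $L$ starting at $x_0$ lifts to $F_0$ from every height in $[a,b]$, because the lift is trapped between the extreme walls. By Lemma \ref{l:lift}, for any given $\ell$, there are an open interval $W\supset[a,b]$ and a neighbourhood $U$ of $F_0$ such that all paths of length at most $\ell$ starting at $x_0$ lift to every $F\in U$ from every height in $W$.

Fix standard generators of $\pi_1(L)$. Their holonomy maps, which depend continuously on $F$, will be denoted by $f$, or by $f$ and $g$. We take $\ell$ large enough for two purposes. First, these maps and their inverses satisfy on $W$ the relations of length at most $4$ of the group. Second, every loop at $x_0$ of length at most $2\operatorname{diam}L+2$ is homotopic to a word in the generators through loops of length at most $\ell$. If $z\in W$ is a common fixed point of the generators, all these loops then have closed lifts from $z$, so the leaf through $z$ is a graph. The converse is clear. Thus the heights of walls in $W$ are the common fixed points, and the openness assertion follows.

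\smallskip
\emph{Setting \textup{(I)}.} If $\pi_1(L)=\Z$, let $\tau(F,z)$ take the value $\operatorname{sign}(f(z)-z)$ on the generator. For the Klein bottle group, choose generators with $fgf^{-1}=g^{-1}$. The class of $f$ generates the first homology modulo torsion, and we use the same definition. Two facts justify it.

First, a fixed point $z$ of $f$ is fixed by $g$. For if $g(z)>z$, then $g^{-1}(z)=f(g(z))>z$, which is absurd, and the case $g(z)<z$ is symmetric. Second, $(fg^j)^2=f^2$ as germs at a common fixed point, and an increasing map moves each point in the same direction as its square. So, on a side where the fixed point is isolated, every germ $f^ig^j=f^{i-1}(fg^j)$ with $i>0$ moves points in the same direction as $f$. This is \eqref{e:slope}.

\smallskip
\emph{Setting \textup{(II)}.} We first extend $f$ and $g$ from a neighbourhood of $[a,b]$ to an action of $\Z^2$ on $\R$. Fix $c>b$ in $W$. By Lemma \ref{l:commute}(a), after exchanging and inverting generators, we may assume that $f(z)>z$ on $(b,c]$ for the foliation $F_0$. Since $f$ and $g$ fix $b$ for $F_0$, we can choose $b<e'<e<d<c$ such that
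$$g(d)<c,\qquad f(e)<d,\qquad g(e)>e',\qquad f(z)>z\ \text{ on }[e',c].$$
These conditions persist for $F$ near $F_0$. Let $\hat f$ be equal to $f$ up to $c$, and to $z\mapsto z+f(c)-c$ beyond $c$. The intervals $\hat f^i([e,f(e)])$, $i\ge0$, tile $[e,+\infty)$. Let $\hat g$ be equal to $g$ up to $f(e)$, and extend it by requiring that
$$\hat g\circ\hat f=\hat f\circ\hat g\quad\text{on }[e,+\infty).$$
As $g(d)<c$, an induction on the tiles shows that $\hat g=g$ up to $d$. Both maps are increasing, tend to $+\infty$, and are continuous in $(F,z)$. They commute on a half-line containing a fixed neighbourhood of $[a,b]$.

Now make the symmetric construction just below $a$, possibly with another choice of generators. After shrinking $U$, we obtain an action of $\Z^2$ on $\R$ which depends continuously on $F$, and whose generators agree with the holonomy maps on a fixed open interval $J\supset[a,b]$.

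For $z\in J\setminus X_F$, apply Lemma \ref{l:commute}(b) to the component containing $z$ of the complement of the common fixed points of this action. Let $\tau(F,z)$ be the resulting form, normalized to length $1$. It is locally constant in $z$. It agrees with the slopes, because near a point of $X_F$ every element of $\Z^2$ acts by its holonomy germ.

It remains to check continuity. Let $(F_j,z_j)\to(F,z)$, and let $\tau'$ be a limit point of $\tau(F_j,z_j)$. If $\gamma\in\Z^2$ satisfies $\langle\tau(F,z),\gamma\rangle>0$, then $\gamma$ moves $z$ upwards for $F$. It therefore moves $z_j$ upwards for $F_j$ when $j$ is large, so $\langle\tau(F_j,z_j),\gamma\rangle\ge0$. Hence $\tau'$ is nonnegative on all integral points of the open half-plane where $\tau(F,z)$ is positive, which forces $\tau'=\tau(F,z)$.
\end{proof}

\section{From jumps to invariants}\label{s:inv}

In a chart $(U,Z,(N_i))$, we keep only the indices $i$ for which the graphs in $N_i$ are marked. For $F\in U$, let $\mu_i(F)$ be the jump of the set of walls of $F$ in $N_i$. By Proposition \ref{p:jump}, each $\mu_i\colon U\to\R/\Z$ is continuous. Since the $N_i$ are disjoint, graphs in distinct $N_i$ can be moved independently by ambient isotopies. Their relative position therefore depends only on the indices.

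\subsection{A locally constant polynomial}

We are in setting (I). Whether two walls of $F$ have disjoint insides depends only on their $Z$-stacks, and it never happens for two walls of the same stack. Call a set of marked stacks \emph{admissible} if all its members have jump $\frac12$ and their insides are pairwise disjoint. The empty set is admissible. Define
$$P_F(t)=\sum_{S\text{ admissible}}t^{|S|}\ \in(\Z/2)[t].$$

\begin{proposition}\label{p:poly}
The polynomial $P_F$ does not depend on $Z$, and it is a locally constant function of $F\in\FF^1(M)$.
\end{proposition}

\begin{proof}
Given $Z$ and $Z'$, define a third polynomial in the same way, with blocks in place of stacks. An admissible set of blocks has at most one member in each $Z$-stack. By Proposition \ref{p:jump}, the number of blocks of jump $\frac12$ in a stack is odd if and only if the stack has jump $\frac12$. Grouping the admissible sets of blocks according to the stacks they meet, we see that the third polynomial equals the one defined by $Z$. By symmetry, it equals the one defined by $Z'$. In a chart, the $\mu_i$ are continuous with values in $\{0,\frac12\}$, so $P_F$ is locally constant.
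\end{proof}

\subsection{Cohomology classes}

We are now in setting (II). A \emph{weight} of order $k\ge1$ is a real function $w$ on $k$-tuples of marked walls, not necessarily disjoint, which is invariant under ambient isotopy and vanishes whenever two entries are graphs in a common collar. In a chart, the value of $w$ on graphs in the interiors of $N_{i_1},\dots,N_{i_k}$ depends only on the indices, and we denote it by $w(i_1,\dots,i_k)$.

For a continuous function $\mu$ with values in $\R/\Z$, let $d\mu$ be the real singular $1$-cocycle whose value on a path is the variation of a lift of $\mu$ along that path.

\begin{proposition}\label{p:class}
For every weight $w$, the cocycles
\begin{equation}\label{e:cocycle}
\sum_{i_1,\dots,i_k}w(i_1,\dots,i_k)\ d\mu_{i_1}\cup\dots\cup d\mu_{i_k}
\end{equation}
associated with any two charts agree on every simplex contained in both. They therefore define a class $c_w\in H^k(\FF^1(M);\R)$.
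\end{proposition}

\begin{proof}
Let $(U,Z,(N_i))$ and $(U',Z',(N'_j))$ be two charts. For $F\in U\cap U'$, let $\mu_{ij}(F)$ be the jump of the set of walls of $F$ contained in $N_i\cap N'_j$. By Proposition \ref{p:jump}, these functions are continuous and
$$\mu_i=\sum_j\mu_{ij},\qquad\mu'_j=\sum_i\mu_{ij}.$$
The cup product of cochains is multilinear, so the difference between the two cocycles is
$$\sum\bigl(w(i_1,\dots,i_k)-w'(j_1,\dots,j_k)\bigr)\ d\mu_{i_1j_1}\cup\dots\cup d\mu_{i_kj_k},$$
where $w'$ refers to the second chart. Suppose that one of these cup products is not zero. Then, for each $l$, some foliation in $U\cap U'$ has a wall $L_l$ which is a graph both in $N_{i_l}$ and in $N'_{j_l}$. Both $w(i_1,\dots,i_k)$ and $w'(j_1,\dots,j_k)$ are equal to $w(L_1,\dots,L_k)$, so the coefficient vanishes.

We have thus defined a cocycle on the complex of singular simplices contained in some chart. The charts form an open cover, so this complex computes the cohomology of $\FF^1(M)$.
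\end{proof}

\begin{remark}
Suppose that $F$ is smooth and that the holonomy of a marked torus $L$ is not infinitely tangent to the identity. By a theorem of Takens \cite{Ta} (see also \cite{BEy}), the time $\alpha$ is then the same on both sides of $L$, so $\sigma_+(L)=\pm\sigma_-(L)$. On a family of foliations all of whose marked walls are of this kind, the $\mu_i$ are locally constant and $c_w$ vanishes. The classes $c_w$ are therefore carried by the infinitely flat germs studied in \cite{Se,Ey1}.
\end{remark}

\section{Infinitely many components}\label{s:comp}

In this section we work in setting (I). Theorem \ref{t:B} follows from the next two statements.

\begin{proposition}\label{p:B}
Let $F$ be a smooth foliation with a tube $V$. If $n=3$, assume that $V$ is not orientable. There are smooth foliations $F_m$, $m\ge1$, equal to $F$ outside $V$ and homotopic to $F$ as hyperplane fields, such that $\deg P_{F_m}\to\infty$.
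\end{proposition}

\begin{lemma}\label{l:nonor}
On a closed non-orientable $3$-manifold, every component of $\PP(M)$ contains a smooth foliation with an orientation-reversing embedded closed transversal.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:B}]
By Thurston's theorem if $n\ge4$, and by Lemma \ref{l:nonor} if $n=3$, every component of $\PP(M)$ contains a foliation to which Proposition \ref{p:B} applies. By Proposition \ref{p:poly}, the polynomial $P$ is constant on each connected component of $\FF^1(M)$. Finally, any foliation $F$ has at least $\deg P_F$ compact leaves.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:B}]
Choose $2m$ disjoint round discs in the interior of $D^{n-1}$, centred on the $x_1$-axis. They are invariant under $A$, so they define disjoint tubes $V_1,\dots,V_{2m}\subset V$. In $V_i$, let $r$ be the distance to the core, and replace $ds$ by the form \eqref{e:twist} with a monotone function $\varphi_i$. We take $\varphi_i=(-1)^i2\pi$ near the core, $\varphi_i=0$ near the boundary, and $\varphi_i'\ne0$ wherever $\varphi_i$ is strictly between these values. This defines $F_m$.

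\smallskip
\emph{The homotopy class.} Write $x=(x_1,x')$ and $\rho=|x'|$. On $V$, the foliation $F_m$ is defined by a form
\begin{equation}\label{e:G}
G_1\,dx_1+G_2\,d\rho+G_3\,ds,
\end{equation}
where $G$ maps the half-disc $\{x_1^2+\rho^2\le1,\ \rho\ge0\}$ to $S^2$. It sends the diameter into the circle $E=\{G_2=0\}$ and the semicircle to $(0,0,1)$. Its class in $\pi_2(S^2,E)\cong H_2(S^2,E)\cong\Z^2$ is determined by its degrees over the two points $(0,\pm1,0)$. In polar coordinates $(r,\vartheta)$ on the $i$-th small half-disc,
$$G=(\sin\varphi_i\cos\vartheta,\ \sin\varphi_i\sin\vartheta,\ \cos\varphi_i).$$
Each of the two points has exactly one preimage there. Its local degree is the sign of $\varphi_i'$, multiplied by a sign independent of $i$. These contributions alternate, so both degrees vanish. Through \eqref{e:G}, a null-homotopy of $G$ gives a homotopy of continuous nonsingular $1$-forms on $V$, relative to $\partial V$, which ends at $ds$. After smoothing, this shows that $F_m$ and $F$ are homotopic in $\PP(M)$.

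\smallskip
\emph{The walls.} A point of $V$ where $G_3\ne0$ lies on a closed transversal of $F_m$, namely a curve on which $x$ is constant, suitably oriented. So the walls of $F_m$ are the walls of $F$, which are disjoint from $V$, and the two hypersurfaces $\{\sin\varphi_i=\pm1\}$ in each $V_i$. These new walls are $S^{n-2}$-bundles over the circle, and Klein bottles if $n=3$. They are therefore marked. Near them, the leaves satisfy $dr/ds=-\cot\varphi_i(r)$, and this function changes sign at the wall. Hence their upper and lower slopes are opposite.

Choose the transverse vector field dual to \eqref{e:G} in $V$, and extend it outside $V$ independently of $m$. It is tangent to $\partial V$, to the $\partial V_i$ and to the hypersurfaces $\{|\varphi_i|=\pi\}$. Each new wall thus forms a stack by itself, of jump $\frac12$. The other stacks and their jumps are those of $F$.

\smallskip
\emph{The polynomial.} The $2m$ walls $\{\sin\varphi_i=1\}$ have pairwise disjoint insides, contained in $V$. The inside of $\{\sin\varphi_i=-1\}$ contains $M\setminus V_i$, so an admissible set containing this wall has at most two elements. The inside of a wall of $F$ either contains $V$ or is disjoint from it. Let $Q$ be the polynomial counting the admissible sets of stacks of $F$ whose insides are all disjoint from $V$. Then $Q(0)=1$ and
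$$P_{F_m}=P_F+\bigl((1+t)^{2m}-1\bigr)Q+R_m,\qquad\deg R_m\le2 .$$
For large $m$, the degree of $P_{F_m}$ is $2m+\deg Q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:nonor}]
We follow the method of Wood \cite{Wo}. By Berstein and Edmonds \cite{BE}, $M$ has an open book decomposition. Spinning the pages around Reeb components along the binding gives a co-oriented foliation $F_0$ which is a fibration over the circle on the exterior of the binding. We may assume that its fibres are connected. Every loop of positive degree in this exterior is then homotopic to a closed transversal, and the fundamental group of the exterior surjects onto $\pi_1(M)$. So the closed transversals of $F_0$ generate $H_1(M;\Z)$, and some of them reverse the orientation.

View co-oriented plane fields as nonsingular vector fields. The first obstruction to a homotopy between two of them lies in $H_1(M;\Z)$. It is additive, and it is represented by the curve along which the two fields are opposite, after a generic perturbation. When it vanishes, the fields differ, up to homotopy, by an element of $\pi_3(S^2)=\Z$ inserted in a ball. Only the parity of this element matters, because $H^3(M;\Z)=\Z/2$.

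Consider the modification \eqref{e:twist} along a closed transversal $\gamma$. If $\varphi$ decreases from $\pi$ to $0$, we call it a half twist. Its first obstruction is $[\gamma]$, up to a universal sign. If $\varphi$ decreases from $2\pi$ to $0$, we call it a full twist. The old and new fields are then opposite along the surface $\{\varphi=\pi\}$. Near this surface, add to the new field a multiple $\beta(s)\partial_\psi$ of the angular field of $D^2$.
\begin{itemize}
\item If the tube is orientable, take $\beta=1$. The two fields are then nowhere opposite.
\item If it is not, take $\beta=\sin\pi s$. They are then opposite along one meridian circle, transversally. The Pontryagin framing of this circle turns once, as the frame $(\partial_r,\partial_\psi)$ does. So the full twist inserts an odd element of $\pi_3(S^2)$.
\end{itemize}
In both cases the first obstruction is zero. Moreover, after a full twist, the surface $\{\varphi=\pi\}$ contains a closed transversal homologous to $-\gamma$.

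Write any class in $H_1(M;\Z)$ as $\sum\pm[\gamma_i]$, where the $\gamma_i$ are closed transversals of $F_0$. Choose also two orientation-reversing closed transversals $\gamma'$ and $\gamma''$. By general position, all these curves can be taken embedded and disjoint. We realize the given class as a first obstruction by one half twist near each $\gamma_i$, preceded by a full twist when the sign has to be reversed. We then correct the parity, if needed, by a full twist along $\gamma'$. This reaches every homotopy class, and $\gamma''$ is still a closed transversal.
\end{proof}

\section{Spheres of foliations}\label{s:spheres}

We now prove Theorem \ref{t:A}, and work in setting (II). Let $V=D^2\times\R/\Z$, with coordinates $(r,\psi,s)$, where $\psi,s\in\R/\Z$. Let $\EE$ be the space of smooth foliations of $V$ which are defined by $ds$ near $\partial V$, based at the foliation by discs. A tube of a smooth foliation $F$ of $M$ gives a based map $\EE\to(\FF(M),F)$. In the same way, a tube $\kappa\colon V\to V$ of the foliation by discs gives a based map $\kappa_*\colon\EE\to\EE$.

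\subsection{The basic loop and its iterates}

Call $\{\frac12\le r\le\frac34\}$ the \emph{shell} of $V$. Choose two disjoint nondegenerate closed intervals $I_+$ and $I_-$ in $(\frac12,\frac34)$, with $I_+$ to the left of $I_-$. Let $\varphi\colon[0,1]\to[-\frac\pi2,\frac\pi2]$ be a smooth function, compactly supported in $(\frac12,\frac34)$, which equals $\pm\frac\pi2$ exactly on $I_\pm$. For $\theta\in\R/\Z$, set
$$\eta_\theta=\cos(2\pi\theta)\,ds+\sin(2\pi\theta)\,d\psi$$
and
$$\omega_\theta=\begin{cases}
\sin\varphi(r)\,dr+\cos\varphi(r)\,\eta_\theta&\text{for $r$ between $I_+$ and $I_-$,}\\
\sin\varphi(r)\,dr+\cos\varphi(r)\,ds&\text{elsewhere.}
\end{cases}$$
This form is smooth in all variables, because $\cos\varphi$ vanishes on $I_\pm$. It is nonsingular, and it is integrable because $\eta_\theta$ is closed. Replacing $\varphi$ by $t\varphi$ in $\omega_0$, for $0\le t\le1$, gives a path in $\EE$ from the base point to $\omega_0$. Let $\lambda$ be the based loop which follows this path, then the loop $(\omega_\theta)$, and then the path backwards. All these foliations are defined by $ds$ outside the shell.

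Given $k$ tubes in $V$ with pairwise disjoint shells, we get a map $\T^k\to\EE$ by inserting $\omega_{\theta_i}$ in the $i$-th shell. We say that this map is \emph{nested} if the first tube is $V$ and each of the others lies in the part $\{r<\frac12\}$ of the previous one, with winding number $2$. We say that it is \emph{split} if two of the tubes are disjoint.

\begin{lemma}\label{l:sphere}
For every $k\ge1$, there is a based map $a_k\colon S^k\to\EE$ whose homology class is a sum, with signs, of the class of one nested map and of classes of split maps.
\end{lemma}

\begin{proof}
Take $a_1=\lambda$. Viewing $D^2$ as the complex unit disc, define tubes
$$\kappa(x,s)=\Bigl(\tfrac14e^{2\pi is}+\tfrac18x,\ 2s\Bigr),\qquad
\iota_t(x,s)=\Bigl(\bigl(1-\tfrac78t\bigr)x+\tfrac34t,\ s\Bigr),\quad0\le t\le1 .$$
The tube $\kappa(V)$ lies in $\{r<\frac12\}$, has winding number $2$, and is disjoint from $\iota_1(V)$. Since $\iota_0$ is the identity, the based loops $\lambda$ and $\lambda'=(\iota_1)_*\lambda$ are homotopic.

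Suppose that $a_{k-1}$ has been constructed. The family $\kappa_*a_{k-1}$ is supported in $\kappa(V)$, where neither $\lambda$ nor $\lambda'$ changes the foliation. Superposition thus defines two maps
$$\lambda\times\kappa_*a_{k-1},\quad\lambda'\times\kappa_*a_{k-1}\colon\ S^1\times S^{k-1}\longrightarrow\EE .$$
Their restrictions to $S^1\vee S^{k-1}$ are homotopic. After a homotopy of the second map, these restrictions are equal. The two $k$-cells then form a sphere $a_k$, whose homology class is the difference of the classes of the two maps.

Among foliations supported in the shell, $\lambda$ is homologous to $(\omega_\theta)$, and the same holds for $\lambda'$ in the shell of $\iota_1(V)$. Now expand the class of $a_{k-1}$, using the bilinearity of the cross product. The first map gives one nested term and some split terms. The second gives only split terms, since $\iota_1(V)$ is disjoint from $\kappa(V)$.
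\end{proof}

\subsection{Knotted tubes}

Let $F\in\FF(M)$ and let $V_0$ be a tube of $F$. Let $F'$ be obtained by inserting $\omega_{1/4}$ in $V_0$. It is joined to $F$ by a path of smooth foliations equal to $F$ outside $V_0$. For $r_0$ strictly between $I_+$ and $I_-$, the circle $\{r=r_0,\ s=0\}$ is a closed transversal of $F'$ which bounds a disc. A thin tube around it is an unknotted solid torus in a ball. By Alexander's theorem \cite{Al}, every knot type is represented by a closed braid in this solid torus, hence by a closed transversal of $F'$ in the ball.

Choose nontrivial knots $K_1,K_2,\dots$ whose groups $G_j$ have pairwise distinct ranks, for instance suitable connected sums of trefoils. Let $V_j$ be a tube of $F'$ in the ball and in $V_0$, with core of type $K_j$. Its exterior has fundamental group $\pi_1(M)*G_j$. By Grushko's theorem, the $V_j$ are pairwise non-isotopic.

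Fix $k$. For marked walls $L_1,\dots,L_k$, set $w_j(L_1,\dots,L_k)=1$ if
\begin{itemize}
\item $\In(L_1)$ is ambient isotopic to $V_j$, and
\item for each $i<k$, $\In(L_{i+1})$ lies in the interior of $\In(L_i)$, with winding number $\pm2$,
\end{itemize}
and set $w_j(L_1,\dots,L_k)=0$ otherwise. If two graphs in one collar have nested insides, the inclusion between the insides is a homotopy equivalence, so its winding number is $\pm1$. Hence $w_j$ is a weight. Let $a_k^j\in\pi_k(\FF(M),F')$ be obtained by inserting $a_k$ in $V_j$.

\begin{proposition}\label{p:A}
We have $\langle c_{w_l},a_k^j\rangle=\pm1$ if $l=j$, and $\langle c_{w_l},a_k^j\rangle=0$ otherwise.
\end{proposition}

\begin{proof}
Let $(F_\theta)_{\theta\in\T^k}$ be obtained by inserting in $V_j$ one of the maps given by Lemma \ref{l:sphere}. In the $i$-th shell, let $A_i^\pm$ be the set of torus leaves with $r\in I_\pm$. Every point of $V_j$ outside these leaves lies on a closed transversal. So the walls of $F_\theta$ are the elements of the $A_i^\pm$ and the walls of $F'$, which are disjoint from $V_j$.

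The core of each of the $k$ tubes is a closed braid in $V_j$, hence a nontrivial knot in a ball. The inside of a wall of $A_i^+$ is a tubular neighbourhood of this knot, so the wall is marked. The inside of a wall of $A_i^-$ is the exterior of the knot. Its fundamental group is not abelian, so the wall is not marked.

Given a value of $\theta$, choose a chart at $F_\theta$ whose vector field is tangent to $\partial V_j$ and to the boundaries of the shells. This is possible because these tori are disjoint and transverse to $F_\theta$. Every collar then lies in a shell or outside $V_j$. By Lemma \ref{l:limit}, the collar is constant along the connected family $A_i^+$. Thus, for nearby parameters, the marked stacks are $A_1^+,\dots,A_k^+$ and some stacks outside $V_j$. The jumps of the latter do not depend on $\theta$.

In the coordinates of the $i$-th tube, the leaves satisfy $dr=-\cot\varphi\;ds$ just below $A_i^+$ and $dr=-\cot\varphi\;\eta_{\theta_i}$ just above it. On both sides $\cot\varphi>0$. The lower and upper slopes are therefore positive multiples of $-[ds]$ and $-[\eta_{\theta_i}]$. So the jump of $A_i^+$ is a function $\nu_i$ of $\theta_i$ alone, of degree $\pm1$.

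By \eqref{e:cocycle}, the pull-back of $c_{w_l}$ to $\T^k$ is represented on small simplices by
$$\sum_{i_1,\dots,i_k}w_l(A_{i_1}^+,\dots,A_{i_k}^+)\ d\nu_{i_1}\cup\dots\cup d\nu_{i_k}.$$
A coefficient can be nonzero only if its $k$ indices are distinct and the corresponding insides are nested. For a split map, all coefficients vanish. For a nested map, only $(i_1,\dots,i_k)=(1,\dots,k)$ can contribute, and its coefficient is $1$ if $l=j$ and $0$ otherwise. The product $d\nu_1\cup\dots\cup d\nu_k$ takes the value $\pm1$ on $[\T^k]$. Lemma \ref{l:sphere} now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
By Proposition \ref{p:A}, the $a_k^j$, $j\ge1$, have linearly independent images in $H_k(\FF^1(M);\R)$. They all take values in the space $\PP_0$ of plane fields equal to $TF$ outside $V_0$. This space has the weak homotopy type of the space of based maps from $V_0/\partial V_0\simeq S^2\vee S^3$ to $S^2$. At any base point, therefore,
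$$\pi_k(\PP_0)\cong\pi_{k+2}(S^2)\oplus\pi_{k+3}(S^2),$$
which is a finitely generated abelian group. The homomorphism $\bigoplus_{j\ge1}\Z\to\pi_k(\PP_0)$ which sends the $j$-th generator to the class of $a_k^j$ thus has a kernel of infinite rank. To each member of an infinite linearly independent family in this kernel, associate the corresponding product of powers of the $a_k^j$. These products are trivial in $\pi_k(\PP_0)$, hence in $\pi_k(\PP(M))$, and their images in $H_k(\FF^1(M);\R)$ are linearly independent. It remains to move the base point from $F'$ to $F$ along the path chosen above.
\end{proof}

\end{document}
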